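\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\aaa}{\mathtt{a}}
\newcommand{\bbb}{\mathtt{b}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\uuu}{\mathtt{u}}
\newcommand{\vvv}{\mathtt{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\la}{\langle}
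\newcommand{\ra}{\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Self-conformal sets without exact overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the dimension drop conjecture for self-conformal sets in the real line. If the defining maps are real analytic and there are no exact overlaps, then the Hausdorff dimension is the minimum of one and the zero of the pressure. This follows from a dimension formula for analytic self-conformal measures which requires no separation condition. For $C^\infty$ maps, we show that the conjecture is false. Thus the positivity of the Hausdorff measure, assumed in a theorem of Angelevska, K\"aenm\"aki, and Troscheit, can be dispensed with for analytic systems but not for smooth ones.
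\end{abstract}

\maketitle

\section{Introduction}

Let $\fii_1,\ldots,\fii_N$ be contractive $C^{1+\alpha}$-maps of a compact interval into itself whose derivatives do not vanish. They determine a self-conformal set, the non-empty compact set $F$ with
\begin{equation*}
  F=\bigcup_{i=1}^N\fii_i(F).
\end{equation*}
Covering $F$ by its images under the compositions $\fii_\iii=\fii_{i_1}\circ\cdots\circ\fii_{i_n}$ shows that $\dimh(F)\le\min\{1,P^{-1}(0)\}$, where
\begin{equation*}
  P(s)=\lim_{n\to\infty}\tfrac1n\log\sum_{\iii\in\{1,\ldots,N\}^n}\|\fii_\iii'\|^s
\end{equation*}
is the pressure. These covers are wasteful if there is an exact overlap, that is, if $\fii_\iii|_F=\fii_\jjj|_F$ for two distinct words. The dimension drop conjecture predicts that nothing else can make the inequality strict.

Angelevska, K\"aenm\"aki, and Troscheit \cite{AKT} proved that Hausdorff measure and content are comparable on $F$. As the principal application, they verified the conjecture when $s=\dimh(F)<1$ and $\HH^s(F)>0$; see \cite[Theorem 4.3]{AKT}. The measure hypothesis is restrictive: they also showed that, for $s<1$, it is equivalent to the weak separation condition. The purpose of this article is to determine whether it can be removed.

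For similitudes, Hochman \cite{Hochman} proved the conjecture under exponential separation, which asks that distinct compositions of length $n$ stay $c^n$ apart for infinitely many $n$. Baker \cite{Baker} and B\'ar\'any and K\"aenm\"aki \cite{BK} showed that this is strictly stronger than the absence of exact overlaps. The self-similar conjecture was recently proved in full by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}. For non-linear maps, Hochman's theorem was extended to M\"obius transformations by Hochman and Solomyak \cite{HS} and to all real analytic systems by Rapaport \cite{Rapaport}, who also raised the problem of replacing exponential separation by the absence of exact overlaps. Sufficient conditions for the exponential separation of analytic systems are given in \cite{BKT,Kaenmaki}.

Our main result, Theorem \ref{thm:main}, gives the dimension of every self-conformal measure of an analytic system, with no separation assumption. It implies the dimension drop conjecture for all analytic self-conformal sets in the real line; see Theorem \ref{thm:sets}. We rely on \cite{KK,OpenAI} only for systems conjugate to self-similar ones. In the opposite direction, Theorem \ref{thm:smooth} provides three $C^\infty$ maps for which the dimension drops although there are no exact overlaps.

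The argument in \cite{KK} uses the fact that independent points of a self-similar set can be added digit by digit. Non-linear systems have no such structure, and we exploit the non-linearity instead. Take a long random word, hide a sparse family of its subwords, and try to recover them from the coded point. If the dimension is less than one, then an entropy increase argument in the spirit of \cite{Hochman,HS,Rapaport} shows that the point, known to any exponential accuracy, reveals little about the hidden maps beyond the sizes and rough locations of their images. On the other hand, we show that if the system is not conjugate to a self-similar one, then the point reveals nearly all of the hidden maps exactly. Comparing the two statements gives the dimension formula.

The second statement is the heart of the proof. If it fails, then we find a sequence of maps $\fii_\iii^{-1}\circ\fii_\jjj$, close to the identity but different from it, which can be predicted both from the past and from the future of the random word. This produces a probability distribution on such maps which is almost invariant under conjugation by every $\fii_i$. The key lemma, Lemma \ref{lem:gap}, shows that there is no such distribution. Its proof takes place in the complex plane and uses vector fields in the closure of a pseudogroup, a technique going back to Nakai \cite{Nakai} and Rebelo \cite{Rebelo}.

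The result for measures is stated in Section \ref{sec:measures} and the results for sets in Section \ref{sec:sets}. Sections \ref{sec:proof-main}--\ref{sec:proof-decode} contain the proof of the main theorem, and the smooth counterexample is constructed in Section \ref{sec:proof-smooth}.

\section{Self-conformal measures} \label{sec:measures}

Let $I\subset\R$ be a non-degenerate compact interval and $N\ge2$. A \emph{conformal iterated function system} is a tuple $(\fii_i)_{i=1}^N$ of $C^{1+\alpha}$-maps $\fii_i\colon I\to I$ with $0<|\fii_i'|<1$ on $I$. The system and its self-conformal set $F$ are called \emph{analytic} if every $\fii_i$ is real analytic in a neighbourhood of $I$.

We write $\Sigma_n=\{1,\ldots,N\}^n$ and $\Sigma_*=\bigcup_{n\ge0}\Sigma_n$. The length of a word $\iii$ is $|\iii|$, its prefix of length $n$ is $\iii|_n$, and $\iii^-$ is obtained by deleting its last letter. Put $r_\iii=\|\fii_\iii'\|=\max_I|\fii_\iii'|$. Logarithms are to base $2$, and $H$ denotes Shannon entropy.

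Fix a probability vector $(p_1,\ldots,p_N)$ with positive entries and let $\omega$ be an infinite word whose letters are independent and have this distribution. A \emph{random word of length $n$} is a word distributed as $\omega|_n$. The \emph{self-conformal measure} $\mu$ is the distribution of $\pi\omega=\lim_{n\to\infty}\fii_{\omega|_n}(z)$, where $z\in I$ is arbitrary. By Feng and Hu \cite{FengHu}, $\mu$ is exact dimensional: the ratio $\log\mu(B(x,r))/\log r$ tends, as $r\downarrow0$, to a constant $\dim(\mu)$ for $\mu$-almost all $x$. The \emph{Lyapunov exponent} and the \emph{random walk entropy} are
\begin{equation*}
  \chi=-\sum_{i=1}^Np_i\int\log|\fii_i'|\,\mathrm{d}\mu
  \quad\text{and}\quad
  h=\lim_{n\to\infty}\tfrac1nH(\fii_{\omega|_n})=\inf_{n\in\N}\tfrac1nH(\fii_{\omega|_n}).
\end{equation*}
Here $H(\fii_{\omega|_n})$ is the entropy of the random map, not of the random word. If there are no exact overlaps, then $h=-\sum_ip_i\log p_i$.

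The main theorem reads as follows. It is proved in Section \ref{sec:proof-main}.

\begin{theorem} \label{thm:main}
  Let $F\subset\R$ be an analytic self-conformal set containing at least two points. Then every associated self-conformal measure $\mu$ satisfies
  \begin{equation*}
    \dim(\mu)=\min\{1,h/\chi\}.
  \end{equation*}
\end{theorem}

For exponentially separated systems this is \cite[Theorem 1.2]{Rapaport}. The assumption on $F$ says that the maps have no common fixed point; otherwise $\mu$ is a point mass.

An analytic system is \emph{linearisable} if there is an analytic diffeomorphism $\psi$ of $I$ onto an interval such that every $\psi\circ\fii_i\circ\psi^{-1}$ is affine. These affine maps are then contractions, and the conjugation preserves $\dim(\mu)$, $h$, and $\chi$. The linearisable case of Theorem \ref{thm:main} is therefore the following result, which we quote from \cite[Theorem 1.1]{KK} and \cite{OpenAI}.

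\begin{theorem}[Kittle and Kogler; OpenAI] \label{thm:linear}
  If $\fii_1,\ldots,\fii_N$ are contractive similitudes of $\R$, then $\dim(\mu)=\min\{1,h/\chi\}$.
\end{theorem}

\section{Dimension drop conjecture} \label{sec:sets}

For analytic systems, we can now remove the assumption $\HH^s(F)>0$ from \cite[Theorem 4.3]{AKT}.

\begin{theorem} \label{thm:sets}
  Let $F\subset\R$ be an analytic self-conformal set. If there are no exact overlaps, then
  \begin{equation*}
    \dimh(F)=\min\{1,P^{-1}(0)\}.
  \end{equation*}
  If $\dimh(F)<1$, then $\dimh(F)=P^{-1}(0)$ if and only if there are no exact overlaps.
\end{theorem}

\begin{proof}
  Write $s=P^{-1}(0)>0$ and suppose that there are no exact overlaps. Then $F$ is not a singleton. By submultiplicativity, $S_n=\sum_{\iii\in\Sigma_n}r_\iii^s\ge1$. Give the system $(\fii_\iii)_{\iii\in\Sigma_n}$ the weights $r_\iii^s/S_n$. By bounded distortion, its entropy $h_n$ and Lyapunov exponent $\chi_n$ satisfy $h_n\ge s\chi_n-O(1)$. Since $\chi_n\to\infty$, Theorem \ref{thm:main} gives $\dimh(F)\ge\min\{1,s\}$.

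  It remains to recall why an exact overlap $\fii_\iii|_F=\fii_\jjj|_F$ forces $\dimh(F)<s$. We may assume that $\diam(F)>0$. Then neither word is a prefix of the other, so $\iii\jjj$ and $\jjj\iii$ are distinct words of the same length $n$ which define the same map on $F$. Deleting one of them from $(\fii_\kkk)_{\kkk\in\Sigma_n}$ preserves $F$ and, by bounded distortion, strictly decreases the zero of the pressure.
\end{proof}

Rapaport \cite{Rapaport} showed that in a non-degenerate analytic family the exceptional parameters form a set of Hausdorff dimension zero. There are in fact only countably many of them.

\begin{corollary}
  Let $(\fii_{i,t})_{i=1}^N$ be conformal iterated function systems on $I$, indexed by $t$ in a compact interval $T$, such that each $(t,x)\mapsto\fii_{i,t}(x)$ is real analytic near $T\times I$. If one of the systems has no exact overlaps, then $\dimh(F_t)=\min\{1,P_t^{-1}(0)\}$ for all but countably many $t$.
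\end{corollary}

\begin{proof}
  By analyticity in $t$, the maps have a common fixed point for only finitely many $t$, and each identity $\fii_{\iii,t}=\fii_{\jjj,t}$ with $\iii\ne\jjj$ holds for only finitely many $t$. For the remaining parameters $F_t$ is infinite, so there are no exact overlaps by analyticity in $x$.
\end{proof}

The next theorem, proved in Section \ref{sec:proof-smooth}, shows that no amount of differentiability can replace analyticity. In particular, the measure hypothesis cannot be omitted from \cite[Theorem 4.3]{AKT} in the class of maps considered there.

\begin{theorem} \label{thm:smooth}
  There is a conformal iterated function system of three $C^\infty$ maps, two of them similitudes, which has no exact overlaps and satisfies
  \begin{equation*}
    \dimh(F)\le\tfrac12<P^{-1}(0)<1.
  \end{equation*}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof-main}

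In Sections \ref{sec:proof-main}--\ref{sec:proof-decode}, the system is analytic, $F$ contains at least two points, and $d=\dim(\mu)$. Implicit constants depend on the system and the probability vector; further dependence is shown by subscripts.

Let $\Omega_t$ be the open $t\rho$-neighbourhood of $I$ in $\C$. If $0<\rho<\frac12$ is small enough, then the maps $\fii_i$ are holomorphic near $\overline{\Omega}_3$ and satisfy $0<|\fii_i'|\le\lambda<1$ there. Hence $\fii_i(\Omega_t)\subset\Omega_{\lambda t}$ for $0<t\le3$. By the chain rule, the functions $\fii_\iii''/\fii_\iii'$ are uniformly bounded on $\Omega_3$. After decreasing $\rho$, both $|\fii_\iii'|$ and $|\operatorname{Re}\fii_\iii'|$ are therefore comparable to $r_\iii$ on $\Omega_3$. As $\Omega_3$ is convex, there is $K\ge1$ such that
\begin{equation} \label{eq:distortion}
  K^{-1}r_\iii|z-w|\le|\fii_\iii(z)-\fii_\iii(w)|\le Kr_\iii|z-w|
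  \quad\text{and}\quad
  K^{-1}r_\iii r_\jjj\le r_{\iii\jjj}\le r_\iii r_\jjj
\end{equation}
for all $z,w\in\Omega_3$ and $\iii,\jjj\in\Sigma_*$.

Write $\la x\ra_t=\lfloor2^tx\rfloor$. Exact dimensionality implies that $H(\la\pi\omega\ra_t)=dt+o(t)$ as $t\to\infty$. Let $z_0$ be the fixed point of $\fii_1$ and define the \emph{cell} of $\iii\in\Sigma_*$ to be
\begin{equation*}
  [\iii]=\bigl(q(\iii),\la\fii_\iii(z_0)\ra_{q(\iii)}\bigr),\quad\text{where}\quad q(\iii)=\lfloor-\log r_\iii\rfloor.
\end{equation*}
It depends only on the map $\fii_\iii$ and records the approximate size and location of $\fii_\iii(I)$. The following facts are immediate from \eqref{eq:distortion}.
\begin{enumerate}[(C1)]
  \item If $[\jjj]=[\kkk]$, then either of the cells $[\iii\jjj]$ and $[\iii\kkk]$ leaves $O(1)$ possibilities for the other.
  \item The pair $([\iii\jjj],q(\iii))$ leaves $O(1)$ possibilities for $[\iii]$, and $0\le q(\iii\jjj)-q(\iii)=O(|\jjj|)$.
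\end{enumerate}

\begin{lemma} \label{lem:cells}
  Let $\uuu$ be a random element of a finite subset of $\Sigma_*$, independent of $\omega$, such that $q(\uuu)=q$ is constant. Let $S=\lfloor\chi M\rfloor$. Then each of $[\uuu\,\omega|_M]$ and $\la\fii_\uuu(\pi\omega)\ra_{q+S}$ has conditional entropy $o(M)$ given the other, uniformly in $\uuu$. In particular,
  \begin{equation} \label{eq:cell-entropy}
    H([\omega|_M])=d\chi M+o(M).
  \end{equation}
\end{lemma}

\begin{proof}
  The integer $k=q(\uuu\,\omega|_M)-q-S$ takes $O(M)$ values. Since $k=q(\omega|_M)-\chi M+O(1)$, the ergodic theorem gives $\E|k|=o(M)$. Once $k$ is known, either variable leaves $O(2^{|k|})$ possibilities for the other. Taking $\uuu$ to be the empty word gives \eqref{eq:cell-entropy}.
\end{proof}

Theorem \ref{thm:main} follows by comparing two propositions, which are proved in Sections \ref{sec:proof-growth} and \ref{sec:proof-decode}. In both, $\vvv_1,\vvv_2,\ldots$ are independent random words of length $M$, and $x$ is an independent point with distribution $\mu$.

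\begin{proposition} \label{prop:growth}
  Suppose that $d<1$. There are numbers $e(M)=o(M)$ such that
  \begin{equation*}
    \limsup_{L\to\infty}\tfrac1LH\bigl(\la\fii_{\vvv_1\cdots\vvv_L}(x)\ra_{CL}\bigm|x,[\vvv_1],\ldots,[\vvv_L]\bigr)\le e(M)
  \end{equation*}
  for all $M,C\in\N$.
\end{proposition}

\begin{proposition} \label{prop:decode}
  Suppose that the system is not linearisable. For every $\beta>0$ there is $Q\in\N$ with the following property. Let $m\ge2$ and $M=(2Q+1)m$, and write $\vvv_l=\bbb_l\aaa_l$ with $|\aaa_l|=m$. Then there is $C\in\N$ such that
  \begin{equation*}
    \limsup_{L\to\infty}\tfrac1LH\bigl(\fii_{\aaa_1},\ldots,\fii_{\aaa_L}\bigm|x,\bbb_1,\ldots,\bbb_L,\la\fii_{\vvv_1\cdots\vvv_L}(x)\ra_{CL}\bigr)\le\beta m+O(\log M).
  \end{equation*}
\end{proposition}

We have no control over how $C$ depends on $m$. What matters is that $e(M)$ does not depend on $C$ and that $Q$ does not depend on $m$.

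\begin{proof}[Proof of Theorem \ref{thm:main}]
  Since $[\iii]$ is a function of $\fii_\iii$, \eqref{eq:cell-entropy} gives $d\chi\le h$. By Theorem \ref{thm:linear}, it remains to show that $h\le d\chi$ when $d<1$ and the system is not linearisable.

  Fix $\beta>0$ and use the notation of Proposition \ref{prop:decode}. Put
  \begin{equation*}
    A=(\fii_{\aaa_l})_{l=1}^L,\quad A'=([\aaa_l])_{l=1}^L,\quad W=(x,\bbb_1,\ldots,\bbb_L),\quad Z=\la\fii_{\vvv_1\cdots\vvv_L}(x)\ra_{CL}.
  \end{equation*}
  As $A$ is independent of $W$, we have
  \begin{equation*}
    Lmh\le H(A\mid W)\le H(A')+H(Z\mid W,A')+H(A\mid W,Z).
  \end{equation*}
  By (C1), the pair $(\bbb_l,[\aaa_l])$ leaves $O(1)$ possibilities for $[\vvv_l]$. Therefore
  \begin{equation*}
    H(Z\mid W,A')\le H(Z\mid x,[\vvv_1],\ldots,[\vvv_L])+O(L).
  \end{equation*}
  Divide by $L$ and let $L\to\infty$. By \eqref{eq:cell-entropy} and the two propositions,
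  \begin{equation*}
    mh\le d\chi m+o(m)+e((2Q+1)m)+\beta m+O(\log((2Q+1)m)).
  \end{equation*}
  Dividing by $m$ and letting $m\to\infty$ gives $h\le d\chi+\beta$. Since $\beta>0$ was arbitrary, the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{prop:growth}} \label{sec:proof-growth}

We assume throughout this section that $d<1$. As in Varj\'u \cite{Varju}, we average entropy over translations of the grid. For a bounded real random variable $X$, or for its distribution, set
\begin{equation*}
  H_t(X)=\int_0^1H(\lfloor2^tX+y\rfloor)\,\mathrm{d}y\quad\text{and}\quad H_{s,t}(X)=H_t(X)-H_s(X).
\end{equation*}
Conditional versions are defined by averaging over conditional distributions. We use the following standard properties.
\begin{enumerate}[(E1)]
  \item $H_t(X)$ is translation invariant and equals $H(\la X\ra_t)+O(1)$. It changes by $O(1)$ if $X$ is perturbed by $O(2^{-t})$. If $X\in I$ and $q=q(\iii)+O(1)$, then $H_{t+q}(\fii_\iii(X))=H_t(X)+O(1)$.
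  \item If $t-s\in\N$, then $H_{s,t}$ is an average of conditional entropies of nested grids. Hence it is a concave function of the distribution, with values in $[0,t-s]$.
  \item If $|X-X'|\le\eps2^{-t}$ with $\eps\le1$, then $|H_t(X)-H_t(X')|=O(\sqrt\eps)$. Indeed, the two integer parts differ by at most one, and for uniformly distributed $y$ they differ with probability at most $\eps$.
\end{enumerate}

\begin{lemma} \label{lem:uniform}
  We have $H_{s,s+b}(\fii_\iii\mu)\le db+O(1)$ for all $s\in\R$, $b\in\N$, and $\iii\in\Sigma_*$.
\end{lemma}

\begin{proof}
  By (E1), it suffices to consider $\mu$. For $j\ge0$, let $\kkk$ be the shortest prefix of $\omega$ with $r_\kkk\le2^{-j}$. Then $\mu=\E(\fii_\kkk\mu)$, so (E1) and (E2) give $H_{s+j,s+j+b}(\mu)\ge H_{s,s+b}(\mu)-O(1)$. The average of the left-hand side over $j\in\{0,b,\ldots,(n-1)b\}$ tends to $db$ as $n\to\infty$.
\end{proof}

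The next two lemmas are variants of the entropy increase theorems in \cite{Hochman,HS,Rapaport,Varju}. We include proofs of the forms we need; the reduction to two-point measures follows \cite{Varju}.

\begin{lemma} \label{lem:convolution}
  For every $\kappa>0$ there is $\delta>0$ such that
  \begin{equation*}
    H_{s,t}(\nu*\theta)\ge H_{s,t}(\theta)+\delta\bigl(H_{s,t}(\nu)-\kappa(t-s)\bigr)-O_\kappa(1)
  \end{equation*}
  whenever $\theta=\fii_\iii\mu$ for some $\iii\in\Sigma_*$, $\nu$ is a finitely supported probability measure on $\R$, and $s<t$ are integers.
\end{lemma}

\begin{proof}
  We first find $\delta_0>0$ and $k\in\N$ such that, if $\nu_0$ is uniformly distributed on two points at distance $2^{-\tau}$, then
  \begin{equation} \label{eq:two-point}
    H_{s,t}(\nu_0*\theta)\ge H_{s,t}(\theta)+\delta_0\quad\text{whenever}\quad s+k\le\tau\le t-k.
  \end{equation}
  Let $X$ have distribution $\theta$, let $\xi\in\{0,1\}$ be an independent fair bit, and put $Y=X+2^{-\tau}\xi$. By translation invariance, $J(t)=H_t(Y)-H_t(X)$ is the mutual information of $\xi$ and $\lfloor2^tY+y\rfloor$, averaged over $y$. We have to bound $J(t)-J(s)$ from below.

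  By Lemma \ref{lem:uniform}, we can fix $b_0\in\N$ such that $H_{\tau-b_0,\tau}(\theta)\le b_0-2$ for all $\tau$ and $\theta$. Let $y$ be uniform on $[0,2^{b_0})$ and let $\zeta_y$ be the distribution of $\lfloor2^\tau X+y\rfloor$. By Pinsker's inequality, the total variation distance between $\zeta_y$ and its shift by one is $O(J(\tau)^{1/2})$ on average. Thus, on average, $\zeta_y$ is within $O_{b_0}(J(\tau)^{1/2})$ of a distribution which is uniform on each block $\{2^{b_0}l,\ldots,2^{b_0}(l+1)-1\}$. The conditional entropy of a variable with $2^{b_0}$ values is uniformly continuous in total variation. Hence a sufficiently small $J(\tau)$ would give $H_{\tau-b_0,\tau}(\theta)\ge b_0-1$. We conclude that $J(\tau)\ge2\delta_0$ for a constant $\delta_0>0$.

  An independently translated grid of mesh $2^{-\tau}$ cuts a given interval of length $2^{-t}$ with probability $2^{\tau-t}$, and then into two pieces. Therefore $J(t)\ge J(\tau)-2^{-k}$. Moreover, $J(s)=O(2^{-k/2})$ by (E3). This proves \eqref{eq:two-point} for large $k$.

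  Now fix an integer $b\ge3/\kappa$, and let $j$ be an integer. Choose a randomly translated grid of mesh $2^{-j}$, choose one of its intervals according to $\nu$, and let $Y$ and $Y'$ be independent samples from $\nu$ conditioned on this interval. Write $\gamma_j=\PP(|Y-Y'|\ge2^{-j-b})$. If $|Y-Y'|<2^{-j-b}$, then $Y'$ leaves at most three possibilities for the subinterval of length $2^{-j-b}$ containing $Y$. Hence
  \begin{equation*}
    H_{j,j+b}(\nu)\le1+\log3+b\gamma_j\le3+b\gamma_j.
  \end{equation*}
  The measure $\nu$ is the average of the uniform distributions on the sets $\{Y,Y'\}$. By concavity, convolution with one of them cannot decrease $H_{j-k,j+b+k}$. Using concavity again, together with \eqref{eq:two-point}, we get
  \begin{equation*}
    H_{j-k,j+b+k}(\nu*\theta)-H_{j-k,j+b+k}(\theta)\ge\delta_0\gamma_j\ge\delta_0\bigl(b^{-1}H_{j,j+b}(\nu)-\kappa\bigr).
  \end{equation*}
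  Summing over $s\le j<t$ proves the lemma with $\delta=\delta_0/(b+2k)$.
\end{proof}

\begin{lemma} \label{lem:growth}
  Let $\kappa$ and $\delta$ be as in Lemma \ref{lem:convolution}. Let $\uuu$ be a random element of a finite subset of $\Sigma_*$, let $W$ be a function of $\uuu$ which determines $[\uuu]$, and let $\vvv$ be an independent random word of length $M$. Then
  \begin{equation*}
    H([\uuu\vvv]\mid W)\ge d\chi M+\delta\bigl(H([\uuu\vvv]\mid W,\vvv)-\kappa\chi M\bigr)-o(M),
  \end{equation*}
  where the error term depends on $\kappa$ but not on $\uuu$ or $W$.
\end{lemma}

\begin{proof}
  Conditioning on $W$, we may assume that $W$ and $[\uuu]$ are constant. Write $q=q(\uuu)$, $\vvv=\omega|_M$, and $X=\fii_\uuu(\pi\omega)$, where $\omega$ is independent of $\uuu$. Then $H_q(X)=O(1)$ and $H([\uuu\vvv]\mid\vvv)=H([\uuu\vvv]\mid\omega)$. By Lemma \ref{lem:cells}, it suffices to prove that
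  \begin{equation} \label{eq:growth}
    H_{q,q+S}(X)\ge dS+\delta\bigl(H_{q,q+S}(X\mid\omega)-\kappa S\bigr)-o(S).
  \end{equation}

  Fix $b\in\N$. The functions $2^{q(\iii)}\fii_\iii'$ are uniformly bounded and equicontinuous on $I$. We can thus divide the values of $\uuu$ into $O_b(1)$ classes within which the derivatives differ by at most $2^{-q-b}$. Conditioning on the class does not increase $H_{q,q+S}(X)$, and it decreases $H_{q,q+S}(X\mid\omega)$ by at most $O_b(1)$. At this cost, we may assume that $|\fii_\uuu'-\fii_\iii'|\le2^{-q-b}$ on $I$ for a fixed word $\iii$ with $q(\iii)=q$.

  Let $j\ge0$ be an integer and let $\kkk$ be the shortest prefix of $\omega$ with $r_\kkk\le2^{-j}$. Then $\pi\omega=\fii_\kkk(x')$, where $x'$ has distribution $\mu$ and is independent of $(\uuu,\kkk)$, and
  \begin{equation*}
    X=(\fii_\uuu-\fii_\iii)(\fii_\kkk(z_0))+\fii_{\iii\kkk}(x')+O(2^{-q-j-b}).
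  \end{equation*}
  Let $\nu_\kkk$ be the distribution of the first term given $\kkk$, and abbreviate $H^*=H_{q+j,q+j+b}$. By (E1) and (E2),
  \begin{equation*}
    H^*(X)\ge\E H^*(\nu_\kkk*\fii_{\iii\kkk}\mu)-O(1)\quad\text{and}\quad H^*(X\mid\omega)=\E H^*(\nu_\kkk)+O(1).
  \end{equation*}
  Furthermore, $H^*(\fii_{\iii\kkk}\mu)=H_{0,b}(\mu)+O(1)=db+o(b)$. Lemma \ref{lem:convolution} now gives
  \begin{equation*}
    H^*(X)\ge db+\delta\bigl(H^*(X\mid\omega)-\kappa b\bigr)-o(b),
  \end{equation*}
  uniformly in $j$ and $\uuu$. Summing over the multiples $j$ of $b$ below $S$, we obtain \eqref{eq:growth} with the error $(S/b)o(b)+O_b(1)$. As $b$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
  Write $\uuu_l=\vvv_1\cdots\vvv_l$ and $W_l=([\uuu_1],\ldots,[\uuu_l])$, and define
  \begin{equation*}
    e(M)=\limsup_{L\to\infty}\tfrac1LH([\uuu_L]\mid[\vvv_1],\ldots,[\vvv_L]).
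  \end{equation*}
  Let us show that $e(M)=o(M)$. By (C2) and \eqref{eq:cell-entropy}, for fixed $M\ge2$,
  \begin{equation*}
    \sum_{l=1}^LH([\uuu_l]\mid W_{l-1})=H(W_L)\le d\chi ML+O(L\log M)+o(L).
  \end{equation*}
  Apply Lemma \ref{lem:growth} to each summand. Since $\kappa$ is arbitrary, we find that
  \begin{equation} \label{eq:small-increments}
    \limsup_{L\to\infty}\frac1L\sum_{l=1}^LH([\uuu_l]\mid W_{l-1},\vvv_l)=o(M).
  \end{equation}
  Fix a representative word in each cell and let $\bar\vvv_l$ represent $[\vvv_l]$. By (C1), replacing $[\uuu_l]$ by $[\uuu_{l-1}\bar\vvv_l]$ changes its conditional entropies by $O(1)$. As $\vvv_l$ is independent of $\uuu_{l-1}$,
  \begin{equation*}
    H([\uuu_{l-1}\bar\vvv_l]\mid W_{l-1},\vvv_l)=H([\uuu_{l-1}\bar\vvv_l]\mid W_{l-1},[\vvv_l]).
  \end{equation*}
  Hence \eqref{eq:small-increments} remains true if we condition on $[\vvv_l]$ in place of $\vvv_l$, and the chain rule gives $e(M)=o(M)$.

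  Now fix $M$ and $C$, and put $Z=\la\fii_{\uuu_L}(x)\ra_{CL}$. It remains to prove that $H(Z\mid x,[\uuu_L])=o(L)$. Write $x=\pi\omega$, with $\omega$ independent of $\uuu_L$, and $\vvv=\omega|_{C'L}$, where $C'\in\N$ satisfies $\lambda^{C'}\le2^{-C}$. By (C2) and \eqref{eq:cell-entropy},
  \begin{equation*}
    H([\uuu_L\vvv]\mid[\uuu_L])=H([\uuu_L\vvv])-H([\uuu_L])+o(L)=d\chi C'L+o(L).
  \end{equation*}
  Lemma \ref{lem:growth}, again with arbitrary $\kappa$, implies that $H([\uuu_L\vvv]\mid[\uuu_L],\vvv)=o(L)$. Since $[\uuu_L\vvv]$ leaves $O(1)$ possibilities for $Z$, we conclude that $H(Z\mid x,[\uuu_L])=H(Z\mid\omega,[\uuu_L])=o(L)$.
\end{proof}

\section{Proof of Proposition \ref{prop:decode}} \label{sec:proof-decode}

We write $\|f\|_E=\sup_E|f|$ and measure the relative distance of two compositions by
\begin{equation*}
  \Delta(\iii,\jjj)=r_\iii^{-1}\|\fii_\iii-\fii_\jjj\|_{\Omega_3}.
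\end{equation*}
This is a complex version of the quantity in the identity limit criterion of \cite{AKT}. By Cauchy's estimate, the derivative of $\fii_\iii-\fii_\jjj$ is $O(r_\iii\Delta(\iii,\jjj))$ on $\Omega_{3\lambda}$. This convex set contains $\fii_\kkk(\Omega_3)$ for every non-empty $\kkk$. Hence, by \eqref{eq:distortion}, there is $K_1\ge1$ such that
\begin{equation} \label{eq:inherit}
  \Delta(\iii\kkk,\jjj\kkk)\le K_1\bigl(\Delta(\iii,\jjj)+r_{\iii\kkk}^{-1}|\fii_{\iii\kkk}(z)-\fii_{\jjj\kkk}(z)|\bigr)
\end{equation}
for all $\iii,\jjj,\kkk\in\Sigma_*$ and $z\in I$.

Below, $\eta>0$ is always small in terms of the system. If $\Delta(\iii,\jjj)\le\eta$, then $\fii_\jjj(\Omega_2)\subset\fii_\iii(\Omega_3)$ by \eqref{eq:distortion}. The map $g_{\iii,\jjj}=\fii_\iii^{-1}\circ\fii_\jjj$ is then holomorphic on $\Omega_2$ and lies within $K\eta\le\frac12$ of the identity there. Let $\GG_\eta$ be the closure of the set of these maps in $C(\overline{\Omega}_1)$. It is compact by Montel's theorem. The conjugations
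\begin{equation*}
  T_i\colon\GG_\eta\to C(\overline{\Omega}_1),\qquad T_ig=\fii_i^{-1}\circ g\circ\fii_i,
\end{equation*}
are well defined and continuous, and $T_ig=\id$ if and only if $g=\id$ by the identity theorem. Denote the pullback of a vector field $X$ under a map $\gamma$ by $\gamma^*X=(X\circ\gamma)/\gamma'$. Taylor's formula gives, pointwise on $\Omega_1$,
\begin{equation} \label{eq:linearised}
  T_ig-\id=(1+O(\eta))\,\fii_i^*(g-\id).
\end{equation}

Let $\Gamma$ be the set of all finite compositions of the maps $\fii_i\colon\Omega_1\to\fii_i(\Omega_1)$ and their inverses, each taken on its natural domain. Put $\sigma=\fii_1'(z_0)$ and let $\psi=\lim_{n\to\infty}\sigma^{-n}(\fii_1^n-z_0)$ be the Koenigs coordinate of $\fii_1$. It is univalent on $\Omega_3$, real on the real axis, and satisfies $\psi\circ\fii_1=\sigma\psi$. Finally, let $\Omega^+=\{z\in\Omega_1:\operatorname{Im}z>0\}$.

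The first lemma combines the method of \cite{Nakai,Rebelo} with the classical description of Lie algebras of vector fields on the line.

\begin{lemma} \label{lem:dichotomy}
  If $\GG_\eta\ne\{\id\}$ for every $\eta>0$, then at least one of the following holds:
  \begin{enumerate}
    \item Every $\psi\circ\fii_i\circ\psi^{-1}$ is a M\"obius transformation.
    \item For any two families $B_1,\ldots,B_k$ and $B_1',\ldots,B_k'$, each consisting of pairwise disjoint closed discs in $\Omega^+$, there is a sequence in $\Gamma$ which, for every $j$, converges uniformly near $B_j$ to the map $z\mapsto a_jz+b_j$, $a_j>0$, taking $B_j$ onto $B_j'$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\lie$ be the set of holomorphic vector fields $Y$ on $\Omega_1$, real on the real axis, such that for each compact $E\subset\Omega_1$,
  \begin{equation*}
    \inf\{\|\gamma-\id-tY\|_E:\gamma\in\Gamma\text{ is defined on }E\}=o(|t|)
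  \end{equation*}
  as $t\to0$ in $\R$. This set is closed under locally uniform limits and real scalar multiples. Composing approximating maps shows that it is closed under sums, and conjugating them shows that $\fii_i^*\lie\subset\lie$. It is also closed under brackets. Indeed, if $\gamma_1=\id+tY_1+o(t)$ and $\gamma_2=\id+tY_2+o(t)$ on a neighbourhood of $E$, then Cauchy's estimate gives
  \begin{equation*}
    \gamma_2^{-1}\circ\gamma_1^{-1}\circ\gamma_2\circ\gamma_1=\id+t^2(Y_1Y_2'-Y_2Y_1')+o(t^2)
  \end{equation*}
  on $E$, and the inverse commutator gives the opposite sign.

  By assumption, there are words with $\Delta(\iii,\jjj)$ positive and arbitrarily small. The points $\fii_\kkk(z_0)$ are dense in the infinite set $F$, so there is a shortest word $\kkk$ with $\fii_{\iii\kkk}(z_0)\ne\fii_{\jjj\kkk}(z_0)$. If it is non-empty, apply \eqref{eq:inherit} to $\kkk^-$ and $z_0$. Appending one letter increases $\Delta$ by at most a bounded factor, so in any case $\Delta(\iii\kkk,\jjj\kkk)=O(\Delta(\iii,\jjj))$. We have thus found $g_n\in\Gamma$ which tend to the identity locally uniformly on $\Omega_1$ and do not fix $z_0$.

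  We now work in the coordinate $\psi$, in which $z_0=0$ and $\fii_1(z)=\sigma z$. On compact sets, uniformly in $l\ge0$,
  \begin{equation*}
    \sigma^{-l}g_n(\sigma^lz)=z+\sigma^{-l}g_n(0)+o(1)
  \end{equation*}
  as $n\to\infty$. Given a small $\eps>0$, choose $l=l(n)$ so that $|\sigma|\eps\le|\sigma^{-l}g_n(0)|\le\eps$, and pass to a subsequence. We see that arbitrarily small non-zero real translations are limits of elements of $\Gamma$. Taking their integer powers shows that the constant field $1$ belongs to $\lie$.

  If $Y\in\lie$ has lowest Taylor term $cz^j$, then $\sigma^{-jl}Y(\sigma^lz)\to cz^j$ as $l\to\infty$, and hence $z^j\in\lie$. Subtracting this term and continuing, we see that every monomial occurring in $Y$ belongs to $\lie$. Bracketing with $1$ shows that $\lie$ is closed under differentiation, and the bracket of $z^2$ and $z^j$ is $(j-2)z^{j+1}$. Consequently, either $\lie$ is the space of real polynomials of degree at most $j$ for some $j\le2$, or $\lie$ contains all real polynomials.

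  In the first case, let $\fii$ be one of the generators. Since $\fii^*\lie\subset\lie$, the functions $\fii(z)^l/\fii'(z)$, $0\le l\le j$, are polynomials of degree at most $j$. If $j\le1$, then $\fii$ is clearly M\"obius. If $j=2$, then $\fii=R_1/R_2$ for coprime polynomials $R_1$ and $R_2$. Here $R_2^2$ divides $1/\fii'$ and $R_1^2$ divides $\fii^2/\fii'$, so both have degree at most one. Thus (1) holds.

  In the second case, return to the original coordinate and let $E\subset\Omega^+$ be a finite union of pairwise disjoint compact convex sets. The image under $\psi$ of the union of $E$ and its reflection in $\R$ has connected complement. By Runge's theorem and symmetrisation, every vector field holomorphic near $E$ is a uniform limit on $E$ of elements of $\lie$. By Euler's method, the flow of an element of $\lie$ is approximated by elements of $\Gamma$ on any compact set whose trajectories stay in $\Omega_1$. Apply this to fields which are affine on one component of $E$ and zero on the others. It follows that we can approximate a translation of one disc along a segment, or a dilation about its centre, while keeping finitely many other discs fixed, as long as the discs remain disjoint and in $\Omega^+$. To obtain (2), shrink the discs $B_j$, move them one at a time along polygonal paths until they are concentric with the discs $B_j'$, and then expand them.
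\end{proof}

We come to the key lemma. For a signed measure, $\|\cdot\|$ denotes the total variation norm.

\begin{lemma} \label{lem:gap}
  If the system is not linearisable, then there are $\eta,\eps>0$ such that
  \begin{equation} \label{eq:gap}
    \sum_{i=1}^N\|T_i\theta-\theta\|\ge\eps
  \end{equation}
  for every Borel probability measure $\theta$ on $\GG_\eta\setminus\{\id\}$. Consequently, for every compact $\KK\subset\GG_\eta\setminus\{\id\}$ there are continuous functions $f_i\colon C(\overline{\Omega}_1)\to[-1,1]$ such that
  \begin{equation} \label{eq:test}
    \sum_{i=1}^N\bigl(f_i(T_ig)-f_i(g)\bigr)\ge\eps/2
  \end{equation}
  for all $g\in\KK$.
\end{lemma}

\begin{proof}
  If the first claim fails, then there are $\eta_n\to0$ and probability measures $\theta_n$ on $\GG_{\eta_n}\setminus\{\id\}$ such that $\|T_i\theta_n-\theta_n\|\to0$ for all $i$. In particular, Lemma \ref{lem:dichotomy} applies.

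  Suppose that its first alternative holds, and work in the coordinate $\psi$. Each $g\in\GG_{\eta_n}\setminus\{\id\}$ is M\"obius and has one or two fixed points on the Riemann sphere. Average the uniform measure on these fixed points with respect to $\theta_n$. Any weak limit of the resulting measures is invariant under every $\fii_i$. Now $\fii_i$ is a real M\"obius transformation with a real attracting fixed point, so its invariant probability measures are supported on its two fixed points, which lie in $\R\cup\{\infty\}$. The maps therefore have a common fixed point in $\R\cup\{\infty\}$. It lies outside $\psi(I)$ since $F$ is not a singleton. Sending it to infinity linearises the system, a contradiction.

  Suppose then that the second alternative holds. Let $X_n=g-\id$, where $g$ has distribution $\theta_n$. This is a random holomorphic function on $\Omega_1$ which does not vanish identically. For each fixed $\gamma\in\Gamma$, we can couple $X_n$ with a copy $X_n'$ of itself so that, with probability tending to one,
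  \begin{equation} \label{eq:coupling}
    X_n'=(1+o(1))\,\gamma^*X_n
  \end{equation}
  uniformly on the domain of $\gamma$. For $\gamma=\fii_i$ this follows from \eqref{eq:linearised} and a maximal coupling of $T_i\theta_n$ and $\theta_n$. Exchanging the two copies gives it for $\fii_i^{-1}$, and gluing couplings gives it for compositions.

  We claim that the ratios $\|X_n\|_B/\|X_n\|_{B'}$ are tight whenever $B,B'\subset\Omega^+$ are disjoint closed discs. Fix $k\ge2$ and pairwise disjoint closed discs $S_1,\ldots,S_k\subset\Omega^+$. Let $E\subset B'$ be a union of $k-1$ disjoint closed discs. By Lemma \ref{lem:dichotomy}(2), applied with a target disc slightly smaller than $S_j$ and target discs slightly larger than the other $S_l$, there are $\gamma_1,\ldots,\gamma_k\in\Gamma$, defined on $B\cup E$, such that
  \begin{equation*}
    \gamma_j(B)\subset S_j\quad\text{and}\quad\gamma_j(E)\supset\bigcup_{l\ne j}S_l.
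  \end{equation*}
  Choose $R$ so that $R^{-1}\le|\gamma_j'|\le R$ on $B\cup E$ for all $j$. If $n$ is large, \eqref{eq:coupling} holds for $\gamma_j$, and $\|X_n'\|_B>2R^2\|X_n'\|_{B'}$, then
  \begin{equation*}
    \|X_n\|_{S_j}>\max_{l\ne j}\|X_n\|_{S_l}.
  \end{equation*}
  These $k$ events are mutually exclusive. Hence $\limsup_{n\to\infty}\PP(\|X_n\|_B>2R^2\|X_n\|_{B'})\le1/k$, which proves the claim.

  Fix a closed disc $B'$ contained in an open disc $V$ with $\overline{V}\subset\Omega^+$. Cover $\partial V$ by finitely many closed discs in $\Omega^+\setminus B'$. By the claim and the maximum principle, the ratios $\|X_n\|_V/\|X_n\|_{B'}$ are tight. By the theorems of Montel and Prokhorov, a subsequence of $X_n/\|X_n\|_{B'}$ converges in distribution, in the locally uniform topology, to a random holomorphic function $Y$ on $V$ with $\|Y\|_{B'}=1$. By Fubini's theorem, there are distinct $z_1,z_2\in V$ at which $Y$ is almost surely non-zero.

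  Use Lemma \ref{lem:dichotomy}(2) once more to choose $\gamma_n\in\Gamma$ converging to $z\mapsto z_1+\frac12(z-z_1)$ near $z_1$ and to the identity near $z_2$. By repeating each term sufficiently many times, we may assume that \eqref{eq:coupling} holds with $\gamma=\gamma_n$. Evaluating it at $z_1$ and $z_2$ and passing to the limit, we find that $|Y(z_1)/Y(z_2)|$ and $2|Y(z_1)/Y(z_2)|$ have the same distribution. This is impossible for a random variable with values in $(0,\infty)$, and \eqref{eq:gap} is proved.

  For the second claim, the left-hand sides of \eqref{eq:test} form a convex subset of $C(\KK)$ as the $f_i$ vary. If it misses the open convex set of functions everywhere greater than $\eps/2$, then the Hahn--Banach theorem gives a probability measure $\theta$ on $\KK$ for which all its elements have integral at most $\eps/2$. The supremum of these integrals is $\sum_i\|T_i\theta-\theta\|$, contradicting \eqref{eq:gap}.
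\end{proof}

The last lemma passes from smallness at a typical point to smallness on a complex disc around it.

\begin{lemma} \label{lem:sublevel}
  For all $k,b\in\N$ there is $C\in\N$ such that, for all sufficiently large $n$,
  \begin{equation*}
    \mu\bigl(\{x\in I:|f(x)|\le2^{-Cn}\text{ and }\|f\|_{B(x,2^{-n})}>2^{-kn}\}\bigr)\le2^{-bn}
  \end{equation*}
  for every holomorphic $f$ on $\Omega_3$ with $|f|\le\diam(\Omega_3)$.
\end{lemma}

\begin{proof}
  Recall first that $\mu(B(x,r))=O(r^c)$ for some $c>0$. Indeed, choose words $\iii$ and $\jjj$ of the same length with $\fii_\iii(I)\cap\fii_\jjj(I)=\emptyset$. For small $r$, the ball misses one of $\fii_{\kkk\iii}(I)$ and $\fii_{\kkk\jjj}(I)$ whenever $|\kkk|$ is at most a small multiple of $\log(1/r)$. Up to this length, each successive block of $|\iii|$ letters of $\omega$ excludes $\pi\omega$ from the ball with conditional probability bounded from below.

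  Put $r=2^{-n}$ and cover $I$ by $O(1/r)$ intervals of length $r$. If such an interval $J$ meets the set in the statement, then there is $z\in\C$ with $|f(z)|>r^k$ and $J\subset B(z,2r)$. Let $R$ be a monic polynomial of degree $l\le k+1$ whose roots, with multiplicity, are among the zeros of $f$ in $B(z,4r)$. The maximum principle gives $|f/R|\le D_k$ on $B(z,\rho)$ for a constant $D_k\ge1$. Thus $r^k<D_k(4r)^l$, which for small $r$ forces $l\le k$. So $f$ has at most $k$ zeros in $B(z,4r)$, and we may let $R$ have all of them as its roots.

  Harnack's inequality for the non-negative harmonic function $\log|D_kR/f|$ on $B(z,4r)$ gives $|f/R|\ge D_k^{-2}r^{3k}$ on $J$. If $C>3k$ and $r$ is small, every $x\in J$ with $|f(x)|\le r^C$ is therefore within $O_k(r^{(C-3k)/k})$ of a root of $R$. The measure in question is thus $O_k(r^{c(C-3k)/k-1})$, and it suffices to take $C$ large.
\end{proof}

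The following proof uses a forward--backward martingale argument, an idea due to Lyons and Zheng \cite{LZ}.

\begin{proof}[Proof of Proposition \ref{prop:decode}]
  Let $\eta$ and $\eps$ be as in Lemma \ref{lem:gap}, and put
  \begin{equation*}
    \beta'=\beta/\log N,\qquad D=N+\max_ip_i^{-1},\qquad c_0=\eps^2/(128D^2).
  \end{equation*}
  Choose $Q\in\N$ so that
  \begin{equation} \label{eq:Q}
    Q\ge16N/\eps\quad\text{and}\quad\exp(c_0\beta'Q)\ge8N^2.
  \end{equation}
  Fix $m$, and write $n=LM$ and $W=(x,\bbb_1,\ldots,\bbb_L)$. We prove the assertion with $Cn$ in place of $CL$, which amounts to renaming $C$.

  For two deterministic sequences $(\iii_l)_{l=1}^L$ and $(\jjj_l)_{l=1}^L$ in $\Sigma_m$, consider the words
  \begin{equation*}
    \uuu=\bbb_1\iii_1\cdots\bbb_L\iii_L=u_1\cdots u_n\quad\text{and}\quad\uuu'=\bbb_1\jjj_1\cdots\bbb_L\jjj_L.
  \end{equation*}
  Call $j$ a \emph{junction} if $j=0$ or if one of the $2L$ displayed subwords of $\uuu$ ends at position $j$. Say that $W$ \emph{confuses} the two sequences if
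  \begin{gather}
    \Delta(\uuu|_j,\uuu'|_j)\le\eta/(2K_1)\quad\text{at every junction }j,\text{ and} \label{eq:junction}\\
    |\fii_\uuu(x)-\fii_{\uuu'}(x)|\le2^{-Cn}. \label{eq:point}
  \end{gather}
  Call the sequences \emph{distant} if $\fii_{\iii_l}\ne\fii_{\jjj_l}$ for at least $\beta'L$ indices $l<L$. We will show that, for large enough $C$,
  \begin{equation} \label{eq:goal}
    \PP(W\text{ confuses some pair of distant sequences})\to0\quad\text{as }L\to\infty.
  \end{equation}

  Let us first see why this suffices. By \eqref{eq:distortion} and the Arzel\`a--Ascoli theorem, the words in any one cell can be divided into $O(1)$ classes within which $\Delta\le\eta/(2K_1)$. Let $\Xi$ list the cells and classes of the prefixes of $\vvv_1\cdots\vvv_L$ at the junctions, and let $Z=\la\fii_{\vvv_1\cdots\vvv_L}(x)\ra_{Cn}$. We may assume that $q(\kkk)\le Cn$ for all $\kkk\in\Sigma_n$. Given $Z$, the value of $q$ at a junction leaves $O(1)$ possibilities for the cell there, and the increments of $q$ between junctions are $O(M)$. Thus $H(\Xi\mid Z)=O(L\log M)$. For a given $W$, any two values of $(\aaa_l)_{l=1}^L$ with the same $Z$ and $\Xi$ are confused. Outside the event in \eqref{eq:goal}, the triple $(W,Z,\Xi)$ therefore leaves at most $2^LN^{m(\beta'L+1)}$ possibilities for $(\fii_{\aaa_l})_{l=1}^L$. Hence
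  \begin{equation*}
    H(\fii_{\aaa_1},\ldots,\fii_{\aaa_L}\mid W,Z)\le\beta mL+O(L\log M)+o(L),
  \end{equation*}
  as required.

  To prove \eqref{eq:goal}, fix two distant sequences. Divide the positions occupied by each $\bbb_l$ into two halves of length $Qm$, which we call \emph{stretches}. Suppose that \eqref{eq:junction} holds. Then $\Delta(\uuu|_j,\uuu'|_j)\le\eta$ for all $j$ between the two junctions bounding a word $\bbb_l$, these junctions included. Indeed, write $\bbb_l=\kkk\kkk'$ and apply \eqref{eq:inherit} with $z=\fii_{\kkk'}(z_0)$. Thus $g_j=g_{\uuu|_j,\uuu'|_j}$ belongs to $\GG_\eta$ for these $j$, and
  \begin{equation} \label{eq:recursion}
    g_j=T_{u_j}g_{j-1}
  \end{equation}
  whenever $j$ lies in a stretch.

  If $\iii_l$ occupies the positions $j+1,\ldots,j+m$, then $\fii_{\iii_l}\circ g_{j+m}=g_j\circ\fii_{\jjj_l}$. When $\fii_{\iii_l}\ne\fii_{\jjj_l}$, one of $g_j$ and $g_{j+m}$ is therefore bounded away from the identity by a constant depending only on $m$. Recall that the $T_i$ are continuous on the compact set $\GG_\eta$ and that $T_ig=\id$ exactly when $g=\id$. By \eqref{eq:recursion}, the maps stay bounded away from the identity along the whole stretch preceding or following $\iii_l$. Consequently, there is a compact set $\KK\subset\GG_\eta\setminus\{\id\}$, depending only on $m$ and $Q$, such that \eqref{eq:junction} implies
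  \begin{equation} \label{eq:in-K}
    g_{j-1},g_j\in\KK\quad\text{for all }j\in J
  \end{equation}
  for some union $J$ of at least $\beta'L$ stretches. Let $f_1,\ldots,f_N$ be the functions given by Lemma \ref{lem:gap} for $\KK$.

  Fix one of the at most $4^L$ possible sets $J$. For an integer $k$ to be chosen, let $\mathcal{E}$ be the event that \eqref{eq:junction} and \eqref{eq:in-K} hold and
  \begin{equation} \label{eq:flat}
    \|\fii_\uuu-\fii_{\uuu'}\|_{B(x,2^{-n})}\le2^{-kn}.
  \end{equation}
  By definition, $g_j$ is determined by $u_1,\ldots,u_j$. We show that on $\mathcal{E}$ it is also nearly determined by $x,u_{j+1},\ldots,u_n$. Let $j\in J$ and write $\uuu=\uuu|_j\kkk$ and $\uuu'=\uuu'|_j\kkk'$. By \eqref{eq:distortion} and \eqref{eq:flat},
  \begin{equation*}
    |g_j(\fii_{\kkk'}(z))-\fii_\kkk(z)|\le Kr_{\uuu|_j}^{-1}2^{-kn}
  \end{equation*}
  for $z\in B(x,2^{-n})$. Consider two outcomes in $\mathcal{E}$ with the same $x,u_{j+1},\ldots,u_n$, and hence with the same $\kkk$ and $\kkk'$. For large $n$, their maps $g_j$ differ by at most $2^{-(k-K_2)n}$ on a disc of radius $2^{-K_2n}$ centred in $I$, where $K_2$ depends only on the system. They differ by at most $1$ on $\Omega_2$. If $k>K_2$, the three circles theorem, with radii $2^{-K_2n}$, $\rho$, and $2\rho$, shows that they differ by at most $2^{1-k/K_2}$ on a disc of radius $\rho$ centred in $I$. By Montel's theorem and the identity theorem, their distance in $C(\overline{\Omega}_1)$ tends to zero as $k\to\infty$, uniformly in $j$ and in large $n$. As the $f_i$ are uniformly continuous on $\KK$, we can fix $k$, independent of $L$, $J$, and the two sequences, so that the values of each $f_i$ at the two maps differ by at most $\eps/(8D)$.

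  We may assume that $\KK$ contains a map $g_*$, since otherwise $\mathcal{E}$ is empty. For $j\in J$, let $\hat g_{j-1}=g_{j-1}$ if $\Delta(\uuu|_{j-1},\uuu'|_{j-1})\le\eta$ and $g_{j-1}\in\KK$, and let $\hat g_{j-1}=g_*$ otherwise. Given $x,u_{j+1},\ldots,u_n$, let $\tilde g_j$ be the value of $g_j$ for the lexicographically first choice of the remaining random letters for which $\mathcal{E}$ occurs, and let $\tilde g_j=g_*$ if there is no such choice. Define
  \begin{equation*}
    U_j=\sum_{i=1}^Nf_i(T_i\hat g_{j-1})-\frac{f_{u_j}(T_{u_j}\hat g_{j-1})}{p_{u_j}}
    \quad\text{and}\quad
    V_j=\frac{f_{u_j}(\tilde g_j)}{p_{u_j}}-\sum_{i=1}^Nf_i(\tilde g_j).
  \end{equation*}
  Then $|U_j|,|V_j|\le D$. The $U_j$, $j\in J$, are martingale differences when the letters are revealed from left to right. The $V_j$, $j\in J$, are martingale differences when $x$ is revealed first and the letters are then revealed from right to left.

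  Write $G=\sum_if_i$. On $\mathcal{E}$, the choice of $k$, \eqref{eq:recursion}, and \eqref{eq:test} give
  \begin{equation*}
    U_j+V_j\ge\sum_{i=1}^Nf_i(T_ig_{j-1})-G(g_j)-\frac\eps8\ge\frac{3\eps}8+G(g_{j-1})-G(g_j).
  \end{equation*}
  The terms involving $G$ telescope along each stretch, and $|G|\le N$. By \eqref{eq:Q}, we thus have $\sum_{j\in J}(U_j+V_j)\ge\eps\#J/4$ on $\mathcal{E}$. One of the two martingale sums is then at least $\eps\#J/8$, and Azuma's inequality yields
  \begin{equation*}
    \PP(\mathcal{E})\le2\exp(-c_0\#J)\le2\exp(-c_0\beta'QmL)\le2(8N^2)^{-mL}.
  \end{equation*}

  Finally, choose $C$ at least as large as in Lemma \ref{lem:sublevel}, for this $k$ and an integer $b\ge2\log N+1$. Since $x$ is independent of the words, the probability that \eqref{eq:point} holds and \eqref{eq:flat} fails is at most $2^{-bn}$ for large $L$. There are at most $N^{2mL}$ pairs of sequences, so the probability in \eqref{eq:goal} is at most
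  \begin{equation*}
    N^{2mL}\bigl(4^L\cdot2(8N^2)^{-mL}+2^{-bn}\bigr).
  \end{equation*}
  This tends to zero as $L\to\infty$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}} \label{sec:proof-smooth}

We start from a system in which two maps coincide and destroy the exact overlaps one at a time. The perturbations have such small supports that the third map remains redundant on most of the set.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
  Let $I=[-2,2]$ and
  \begin{equation*}
    \fii_1(x)=\tfrac16x-1,\qquad\fii_2(x)=\tfrac16x+1,\qquad\fii_3(x)=\fii_1(x)+g(x),
  \end{equation*}
  where $g\in C^\infty(\R)$ will satisfy $|g|,|g'|\le\frac1{50}$. All the derivatives then lie in $[\frac17,\frac15]$, so
  \begin{equation*}
    \frac12<\frac{\log3}{\log7}\le P^{-1}(0)\le\frac{\log3}{\log5}<1.
  \end{equation*}
  Whatever $g$ is, $F$ contains the self-similar set $E$ of $(\fii_1,\fii_2)$. If one word is a proper prefix of another, then the corresponding maps differ on $F$. Moreover, common prefixes can be cancelled, and $\fii_2(I)$ is disjoint from $\fii_1(I)\cup\fii_3(I)$. It therefore suffices to rule out exact overlaps between words of the form $3\iii$ and $1\jjj$. Let $(\iii_n,\jjj_n)_{n\ge1}$ enumerate $\Sigma_*\times\Sigma_*$.

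  Starting from $g=0$, at the $n$th step we choose a point $x_n\in E$, a possibly empty compact interval $J_n$, an integer $k_n$, and a set $W_n\subset\Sigma_{k_n}$ with
  \begin{equation} \label{eq:few-words}
    \#W_n\cdot5^{-k_n/2}\le\tfrac1{10}2^{-n},
  \end{equation}
  and we add to $g$ a smooth function supported in $J_n$, in such a way that
  \begin{equation} \label{eq:open}
    \fii_{3\iii_n}(x_n)\ne\fii_{1\jjj_n}(x_n)\quad\text{and}\quad\fii_\kkk(I)\cap J_n=\emptyset\text{ for all }\kkk\in\Sigma_{k_n}\setminus W_n.
  \end{equation}
  These conditions are open with respect to uniform perturbations of $g$, and the function added at the $n$th step can be taken arbitrarily small in the $C^n$-norm. We can therefore ensure that the sum converges in $C^\infty$ to a function $g$ with $|g|,|g'|\le\frac1{50}$ for which \eqref{eq:open} holds for every $n$.

  Let us carry out the $n$th step, writing $\iii=\iii_n$ and $\jjj=\jjj_n$. If the current maps $\fii_{3\iii}$ and $\fii_{1\jjj}$ differ at a point of $E$, then we call it $x_n$, take $J_n$ and $W_n$ to be empty, and add nothing. Suppose that they agree on $E$.

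  For all but finitely many $x\in E$, the point $y=\fii_\iii(x)$ differs from $\fii_\kkk(x)$ for every proper suffix $\kkk$ of $\iii$ or $\jjj$. Indeed, if $\iii=\iii'\kkk$ with $\iii'$ non-empty, then equality makes $y$ the fixed point of $\fii_{\iii'}$. If $\jjj=\jjj'\kkk$ with $\jjj'$ non-empty, then equality gives $\fii_3(y)=\fii_{1\jjj'}(y)$. This equation has at most one solution, because $\fii_3'\ge\frac17>\frac1{25}\ge\fii_{1\jjj'}'$.

  Let $\nu$ be the image under $\fii_\iii$ of the natural measure on $E$. Since $\log2/\log6>\frac13$, there is $C$ such that $\nu(J)\le C\diam(J)^{1/3}$ for all intervals $J$. Let $N_k(y)$ be the number of words $\kkk\in\Sigma_k$ with $y\in\fii_\kkk(I)$. As $3<5^{5/6}$, we have
  \begin{equation*}
    \int\sum_{k=1}^\infty5^{-k/2}N_k(y)\,\mathrm{d}\nu(y)\le4^{1/3}C\sum_{k=1}^\infty3^k5^{-5k/6}<\infty.
  \end{equation*}
  Hence we can choose $x_n\in E$, outside the finite exceptional set above, such that $y=\fii_\iii(x_n)$ satisfies $5^{-k/2}N_k(y)\to0$. For a large $k_n$, the set $W_n=\{\kkk\in\Sigma_{k_n}:y\in\fii_\kkk(I)\}$ satisfies \eqref{eq:few-words}. Let $J_n$ be a compact interval centred at $y$ which misses $\fii_\kkk(I)$ for all $\kkk\in\Sigma_{k_n}\setminus W_n$, and misses $\fii_\kkk(x_n)$ for all proper suffixes $\kkk$ of $\iii$ and $\jjj$. Add to $g$ a small bump function which is supported in $J_n$ and non-zero at $y$. This leaves $\fii_\iii(x_n)$ and $\fii_{1\jjj}(x_n)$ unchanged but changes $\fii_{3\iii}(x_n)$. Thus \eqref{eq:open} holds and the step is complete.

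  By \eqref{eq:open}, the limiting system has no exact overlaps. Since $\fii_3=\fii_1$ outside $\bigcup_nJ_n$, the second condition in \eqref{eq:open} gives
  \begin{equation*}
    F\subset\fii_1(F)\cup\fii_2(F)\cup\bigcup_{n=1}^\infty\bigcup_{\kkk\in W_n}\fii_{3\kkk}(F).
  \end{equation*}
  By \eqref{eq:few-words}, the Hausdorff content of $F$ therefore satisfies
  \begin{equation*}
    \HH^{1/2}_\infty(F)\le\Bigl(\frac2{\sqrt5}+\frac1{10}\Bigr)\HH^{1/2}_\infty(F).
  \end{equation*}
  The content is finite and the factor is less than one. Hence $\HH^{1/2}_\infty(F)=0$ and $\dimh(F)\le\frac12$.
\end{proof}

\end{document}
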